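\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title[Rewriting systems for graphs of free groups and one-relator groups]{Finite complete rewriting systems for graphs of free groups without stabilisation, and for all one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fundamental group of every finite graph of finitely generated free groups has a finite complete rewriting system. Gray and Linton recently obtained such a system for the free product of the group with a free group of rank two; we remove the free factor. Combining our methods with an induction along the Magnus hierarchy, we then show that every finitely generated one-relator group has a finite complete rewriting system. In particular, all these groups are autostackable and have rational cross-sections.
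\end{abstract}

\maketitle

\section{Introduction and summary of results}

A finite complete rewriting system for a group is a finite list of substitution rules which, applied in any order, bring every word to a normal form depending only on the element it represents. Such a system solves the word problem, and its normal forms make up a regular language. Examples are known for surface groups \cite{LeC}, constructible soluble groups \cite{GS} and right-angled Artin groups \cite{HM}, among others. General constructions are scarce. One reason is that every subword of a normal form must itself be a normal form, and natural constructions often achieve this only at the cost of a free factor. For instance, Pride and Wang \cite{PW} showed that if $H$ has index $n$ in a group with a finite complete rewriting system, then $H*F_{n-1}$ has one. Here and below $F_k$ is free of rank $k$.

This paper is concerned with two questions.
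\begin{enumerate}
\item Does the fundamental group of a finite graph of finitely generated free groups have a finite complete rewriting system?
\item Is there a finite complete rewriting system for each one-relator group? See \cite{OK}, \cite[Problem 2.9]{DDM} and \cite[Section 1.8.3]{LNB}.
\end{enumerate}

Gray and Linton \cite[Theorem 1.1]{GL} answered the first question up to a free factor. If $G$ is such a group and the graph has $n$ vertices, they showed that $G*F_k$ has a finite complete rewriting system for $k=\min\{2,n-1\}$, and that $G*\Z$ has one if $G$ has a proper subgroup of finite index. Our main theorem says that no free factor is needed.

\begin{theorem}\label{thm:free}
The fundamental group of a finite graph of finitely generated free groups has a finite complete rewriting system.
\end{theorem}

This includes all generalised Baumslag--Solitar groups and all amalgams of finitely generated free groups over finitely generated subgroups. By Dunwoody's resolution (see \cite[Lemma 1]{BF}), a finitely presented group acting on a tree with free vertex stabilisers splits as a finite graph of finitely generated free groups. So the free factor also disappears from \cite[Corollary 1.4]{GL}.

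\begin{corollary}
A finitely presented subgroup of the fundamental group of any graph of free groups has a finite complete rewriting system.
\end{corollary}

One case of Theorem~\ref{thm:free} does not need the vertex groups to be free.

\begin{theorem}\label{thm:locfin}
Let $G$ act cocompactly on a locally finite tree. If some vertex stabiliser has a finite complete rewriting system, then so does $G$.
\end{theorem}

On the second question, Gray and Linton \cite[Theorem 1.5 and Corollary 1.7]{GL} dealt with the one-relator groups that are virtually mapping tori of free groups, among them all those with torsion. According to the recent preprints \cite{OA1,OA2}, which we do not use, this covers every one-relator group without Baumslag--Solitar subgroups. It does not cover the Baumslag--Gersten group $\langle a,t\mid a^{a^t}=a^2\rangle$. Hermiller and Mart\'{\i}nez-P\'erez \cite{HMP} proved that this group is autostackable, and the existence of a finite complete rewriting system for it is recorded as open in both \cite{HMP} and \cite{GL}. We answer the second question in full.

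\begin{theorem}\label{thm:onerel}
Every finitely generated one-relator group has a finite complete rewriting system.
\end{theorem}

Groups with finite complete rewriting systems are autostackable \cite[Corollary 5.4]{BHH}. We therefore get the following, which answers \cite[Question 5.2]{GL}.

\begin{corollary}
Every finitely generated one-relator group is autostackable and has a rational cross-section.
\end{corollary}

Both main proofs rest on one observation. Enlarging an edge group inside one vertex group adds a free factor to the vertex group at the other end, and leaves the fundamental group unchanged. This move is one of the folds of Bestvina and Feighn \cite{BF}. For graphs of free groups we use it to give all edge groups infinite index, after which rewriting systems for the vertex groups can be glued along shared letters. The move is unavailable when the Bass--Serre tree is locally finite, and there we argue geometrically. For one-relator groups we first construct rewriting systems adapted to Magnus subgroups, allowing free factors at every level of the hierarchy (Theorem~\ref{thm:magnus}). At the top level, the move supplies the free factors that have been used.

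Section~\ref{sec:combine} contains the general tools, several of which adapt constructions from \cite{GL,GS,PW}. Theorems~\ref{thm:free} and~\ref{thm:locfin} are proved in Section~\ref{sec:free}, and Theorem~\ref{thm:onerel} in Section~\ref{sec:onerel}.

\section{Combining and contracting rewriting systems}\label{sec:combine}

\subsection{Rewriting systems with several nodes}

It is convenient to rewrite paths in a graph, as is usual for categories and groupoids (see \cite{BH}). Consider a finite directed graph. We call its vertices \emph{nodes}, its edges \emph{letters} and its directed paths \emph{words}; there is an empty word $\epsilon$ at each node. Assign to each letter a \emph{value} in a group $G$, and extend multiplicatively to words. A \emph{rule} $u\to v$ is a pair of words with the same initial node, terminal node and value. It is applied by replacing a subword $u$ by $v$, and a word is \emph{irreducible} if no rule applies to it. Such a graph with finitely many rules is a \emph{system for $G$} if:
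\begin{enumerate}
\item it is \emph{terminating}: rules cannot be applied indefinitely to any word;
\item for all nodes $p,q$ and all $g\in G$, exactly one irreducible word from $p$ to $q$ has value $g$.
\end{enumerate}
A \emph{finite complete rewriting system} for $G$ is the same thing as a system with one node. For short, we call it a \emph{one-node system}.

Two operations take systems for $G$ to systems for $G$. The \emph{reverse} of a system is obtained by reversing all letters and words and inverting all values. To \emph{rebase} a system, choose $g_p\in G$ for each node $p$, and replace the value $x$ of each letter from $p$ to $q$ by $g_pxg_q^{-1}$.

In a terminating system, call a word \emph{smaller} than $w$ if it is obtained from $w$ by one or more steps, each of which applies a rule or passes to a proper subword. This order is well founded, since the rules applied along a descending chain can all be applied within its first word. Suppose that the words in some rewriting sequence are cut into a fixed number of pieces, and that each step decreases one piece in a well-founded order and leaves the pieces to its left unchanged. Then the sequence is finite. We call this the \emph{left-to-right argument}.

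\subsection{Relative systems}

A finite set $Z\subset G$ is \emph{free} if it freely generates $\langle Z\rangle$. A system is \emph{relative to $Z$ at the node $q$} if each $z\in Z^{\pm1}$ is the value of a distinguished loop at $q$, also written $z$, the cancellations $zz^{-1}\to\epsilon$ are rules, and no other rule has a left-hand side ending in one of these \emph{$Z$-letters}. It is then relative to every subset of $Z$. A \emph{$Z$-word} is a possibly empty word in the $Z$-letters.

In such a system, the irreducible words from a node $p$ to $q$ are the words $wu$, where $w$ is irreducible and does not end in a $Z$-letter, and $u$ is a reduced $Z$-word. So these words $w$ form a transversal for $G/\langle Z\rangle$.

Parts (1) and (3) of the next lemma are relative forms of the arguments of Pride--Wang \cite{PW} and Groves--Smith \cite{GS}.

\begin{lemma}\label{lem:basic}
Let $Z\subset G$ be a free set.
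\begin{enumerate}
\item If $G$ has a system with $n$ nodes relative to $Z$, then $G*F_{n-1}$ has a one-node system relative to $Z$.
\item If $G$ has a one-node system relative to $Z$ and $U$ is finite, then $G*F(U)$ has one relative to $Z\cup U$.
\item If $G$ has a one-node system relative to $Z$, then so does any group containing $G$ with finite index.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $d_p=1$ for the node $p$ carrying the $Z$-letters, and let the $d_p$ for the other nodes be a basis of $F_{n-1}$. Replace the value $x$ of a letter from $p$ to $q$ by $d_pxd_q^{-1}$, and identify all nodes. Cut a string of letters into maximal paths of the old graph. Each rule acts within one piece and the number of pieces never increases, so the system terminates. The irreducible strings correspond bijectively to the expressions
\[
(d_{p_1}g_1d_{q_1}^{-1})\cdots(d_{p_m}g_md_{q_m}^{-1})\qquad (g_i\in G)
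\]
in which $q_i\ne p_{i+1}$, and $g_i\neq1$ whenever $p_i=q_i$. These are the normal forms for $G*F_{n-1}$, viewed as a graph of groups in which $n$ edges join $G$ to a trivial vertex group.

(2) Add the letters $U^{\pm1}$ and their cancellation rules.

(3) Add a letter $u$ for a representative of each left coset other than $G$. For every letter $x$, old or new, add the rule that rewrites $xu$ as at most one new letter followed by an old irreducible word. The number of new letters never increases, and while it is constant the left-to-right argument applies to the pieces between them. Uniqueness of irreducible words is clear.
\end{proof}

\subsection{Coset systems and admissible subgroups}

The next notion is a variant of the compatible rewriting systems of \cite{GL}. Let $M\leqslant G$. A \emph{coset system for $M$} is obtained from a system for $G$ by adding a node $\infty$, finitely many letters from old nodes to $\infty$, and finitely many rules between words ending in the new letters. The new letters are called \emph{markers} and take values in $G/M$, as do the words that end in them. We require that the rules preserve values, that the enlarged system terminates, and that for each old node $p$ every coset is the value of exactly one irreducible word from $p$ to $\infty$. As soon as there is a marker, the existence of such a word follows from termination.

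\begin{lemma}\label{lem:marker}
Let $Z\subset G$ be a free set. If $\langle Z\rangle$ has a coset system with $n$ old nodes, then $G$ has a system with $n+1$ nodes relative to $Z$.
\end{lemma}

\begin{proof}
Replace the value of each marker by a representative in $G$. Add $Z$-letters at $\infty$, with their cancellation rules. Append a $Z$-word to the right-hand side of each marker rule so that it preserves values in $G$. Some marker $\lambda$, say from $p$, is irreducible. Add a letter $\mu$ from $\infty$ to $p$ with the inverse value, and the rules
\[
\mu\lambda\to\epsilon,\qquad \omega\mu\to w_\omega,\qquad z\mu\to\mu w_z
\]
for all markers $\omega$ and $z\in Z^{\pm1}$, where $w_\omega,w_z$ are old words with the required values. The number of occurrences of $\mu$ never increases. While it is constant, cut at each $\mu$ and after each marker, and use the left-to-right argument.

In an irreducible word, $\mu$ can only come first. So the irreducible words between old nodes are as before, and those from $\infty$ to an old node are the $\mu w$ with $w$ old and irreducible. Those from an old node to $\infty$ are the $wu$, with $w$ irreducible in the coset system and $u$ a reduced $Z$-word. Those from $\infty$ to itself are the words $u$ and the words $\mu wu$ with $w\neq\lambda$. In each case every value occurs exactly once.
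\end{proof}

The rules in the following lemma are those of \cite[Theorem 3.1]{GL}, for a particular spanning tree.

\begin{lemma}\label{lem:schreier}
Suppose that $G$ has a one-node system relative to $S$. Let $D\leqslant\langle S\rangle$ be finitely generated and let $Z\subseteq S$. Then the system extends to a coset system for $D$ with a single marker $\omega$, of value $D$, such that an irreducible word $w\omega$ has value in $\langle Z\rangle D/D$ if and only if $w$ is a $Z$-word.
\end{lemma}

\begin{proof}
The Schreier graph on $\langle S\rangle/D$ has an edge labelled $s$ from $\xi$ to $s\xi$. Choose a spanning tree of the connected subgraph formed by $\langle Z\rangle D/D$ and its $Z$-edges, and extend it to a spanning tree $\Theta$ of the whole graph. As $D$ is finitely generated, only finitely many edges lie outside $\Theta$. An $S$-word, read from right to left, traces a path starting at $D$. Let $p_\xi$ trace the geodesic in $\Theta$ to $\xi$. Add the rule $sp_\xi\omega\to p_{s\xi}\omega$ whenever $s\in S^{\pm1}$ and the edge labelled $s$ at $\xi$ is outside $\Theta$.

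Write a word as $wu\omega$ with $u$ an $S$-word of maximal length. A step either makes $w$ smaller, or fixes $w$ and lexicographically decreases the pair consisting of the number of edges outside $\Theta$ traced by $u$ and the length of $u$. So the system terminates. The irreducible words are the $wp_\xi\omega$ with $w$ in the transversal for $G/\langle S\rangle$, and the lemma follows.
\end{proof}

Call a finitely generated free subgroup $P\leqslant G$ \emph{admissible} if, for some $k$, the group $G*F_k$ has a one-node system relative to a basis of $P$. Admissibility in $G$ and in $G*F_j$ are equivalent. By Lemmas~\ref{lem:marker} and~\ref{lem:basic}(1), a finitely generated free subgroup with a coset system is admissible.

\begin{corollary}\label{cor:uniform}
Let $P\leqslant G$ be admissible. For all sufficiently large $k$, the following holds: for every free set $Z\subset P$, the group $G*F_k$ has a one-node system relative to $Z$. In particular, finitely generated subgroups of $P$ are admissible.
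\end{corollary}

\begin{proof}
If $G*F_j$ has a one-node system relative to a basis of $P$, then Lemmas~\ref{lem:schreier} and~\ref{lem:marker} give it a two-node system relative to $Z$. By Lemma~\ref{lem:basic}, any $k\geqslant j+1$ will do.
\end{proof}

It will matter that $k$ does not depend on $Z$.

\subsection{Graphs of groups}\label{sec:gog}

We use the conventions of \cite{Serre}. Let $\cG$ be a finite connected graph of groups with finitely generated free edge groups. For an oriented edge $e$ with origin $o(e)$, let $C_e\leqslant G_{o(e)}$ be the image of the edge group. Choose bases $Z_e$ of the $C_e$ that correspond under bijections $Z_e\to Z_{\bar e}$, $z\mapsto\bar z$, so that $t_e^{-1}zt_e=\bar z$ in $\pi_1(\cG)$. Here $t_e$ is the stable letter, which is trivial for $e$ in a fixed spanning tree. The following is a form of \cite[Theorem 2.9]{GL}.

\begin{lemma}\label{lem:combine}
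Suppose that each $G_v$ has a system which, for every edge $e$ with origin $v$, is relative to $Z_e$ at some node $q_e$. To the disjoint union of these systems add a letter $t_e$ from $q_e$ to $q_{\bar e}$ for each $e$, and the rules
\[
t_et_{\bar e}\to\epsilon,\qquad zt_e\to t_e\bar z\quad(z\in Z_e^{\pm1}).
\]
The result is a system for $\pi_1(\cG)$.
\end{lemma}

\begin{proof}
The number of letters $t_e$ never increases, and while it is constant the left-to-right argument applies. The irreducible words are the $w_0t_{e_1}w_1\cdots t_{e_n}w_n$ in which every $w_i$ is irreducible, $w_{i-1}$ does not end in a $Z_{e_i}$-letter, and $w_i\neq\epsilon$ if $e_{i+1}=\bar e_i$. Given its initial node, $w_{i-1}$ ranges over a transversal for $G_{o(e_i)}/C_{e_i}$. When $e_{i+1}=\bar e_i$, the excluded word $\epsilon$ is the representative of the trivial coset. Now apply the normal form theorem \cite{Hig}.
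\end{proof}

Forgetting the nodes would cost a free factor. The next lemma merges two nodes at no cost. For $i\in\{1,2\}$ we always write $i'=3-i$.

\begin{lemma}[Contraction]\label{lem:contract}
Let a system for $G$ be relative to the same set $Z$ at two distinct nodes $q_1,q_2$, and write $z_i$ for the $Z$-letter at $q_i$ of value $z$. Suppose that there are letters $t_i$ from $q_i$ to $q_{i'}$, of value $1$, and that the rules in which they occur are exactly
\begin{equation}\label{eq:tidy}
t_it_{i'}\to\epsilon,\qquad z_it_i\to t_iz_{i'}\qquad(i=1,2,\ z\in Z^{\pm1}).
\end{equation}
Delete these letters and rules, and identify $q_1$ with $q_2$ and each $z_1$ with $z_2$. The result is a system for $G$ relative to $Z$.
\end{lemma}

\begin{proof}
A \emph{block} of an old word is a maximal subword made of $Z$-letters and letters $t_i$. Call the word \emph{tidy} if no rule \eqref{eq:tidy} applies, that is, if each block consists of at most one $t_i$ followed by a $Z$-word. Erasing the $t_i$ maps old words to new words. This map preserves values, and the rules \eqref{eq:tidy} do not change the image of a word. Once old end nodes are fixed, each new word has exactly one tidy preimage, which we call its lift.

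Let $u\to v$ be an old rule not in \eqref{eq:tidy}. We claim that an occurrence of the image of $u$ in a new word lifts to an occurrence of $u$, except that a cancellation of $Z$-letters may lift to its copy at the other node. This is clear for such cancellations. Otherwise $u$ ends in a letter that is not a $Z$-letter. In a lift, a run of $Z$-letters lies at the initial node of the next letter, and a letter $t_i$ is inserted only at the front of a (possibly empty) run, when the nodes on the two sides disagree. Since $u$ is a path, the claim follows.

Thus each new rewriting step lifts to an old step followed by applications of \eqref{eq:tidy}, and a new word is irreducible exactly when its lift is.
\end{proof}

\begin{proposition}\label{prop:onenode}
If each $G_v$ has a one-node system that is relative to $Z_e$ for all $e$ with origin $v$, then $\pi_1(\cG)$ has a one-node system.
\end{proposition}

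\begin{proof}
Apply Lemma~\ref{lem:combine}, and then Lemma~\ref{lem:contract} to each edge of the spanning tree in turn. A contraction preserves the hypotheses for the remaining edges.
\end{proof}

We can now describe the move from the introduction. Suppose that $U\subset G_{o(e)}$ is finite and $\langle C_e,U\rangle=C_e*F(U)$. To \emph{enlarge $e$ by $U$}, take a copy $\bar U$ of $U$ and replace $G_{o(\bar e)}$, $C_e$, $C_{\bar e}$ by
\[
G_{o(\bar e)}*F(\bar U),\qquad C_e*F(U),\qquad C_{\bar e}*F(\bar U).
\]
This only adds generators $\bar u$ and relations $\bar u=t_e^{-1}ut_e$, so it does not change $\pi_1(\cG)$.

\subsection{HNN-extensions}\label{sec:hnn}

When $\cG$ is a single loop, the two ends of the edge may use different systems. Let
\begin{equation}\label{eq:hnn}
G=\langle K,t\mid t^{-1}zt=\bar z\ \ (z\in Z_1)\rangle,
\end{equation}
where $Z_1,Z_2\subset K$ are free sets and $z\mapsto\bar z$ denotes both a bijection $Z_1\to Z_2$ and its inverse. Put $C_i=\langle Z_i\rangle$.

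Suppose that, for $i=1,2$, the group $K$ has a one-node system $\cS_i$ relative to $Z_i$, with node $i$. To $\cS_1\sqcup\cS_2$ add letters $f_i$ from $i$ to $i'$, of value $1$, and the rules
\[
f_if_{i'}\to\epsilon,\qquad xf_i\to f_iw_x,
\]
where $x$ runs over the letters of $\cS_i$ and $w_x$ is a word of $\cS_{i'}$ with the same value. The number of letters $f_i$ never increases, so the left-to-right argument gives termination. An irreducible word consists of at most one $f_i$ followed by an irreducible word of $\cS_1$ or $\cS_2$. So we have a system $\cK$ for $K$ which is relative to $Z_i$ at $i$. Lemma~\ref{lem:combine} turns it into a two-node system $\cH$ for $G$. This has additional letters $t_i$ from $i$ to $i'$, where $t_1$ has value $t$ and $t_2$ has value $t^{-1}$. We call them the \emph{$t$-letters}.

\begin{proposition}\label{prop:hnn}
In \eqref{eq:hnn}, suppose that $K$ has a one-node system relative to $Z_1$ and one relative to $Z_2$. Then $G$ has a one-node system relative to $Z_1$, and also one relative to $\{t\}$.
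\end{proposition}

\begin{proof}
Rebase $\cH$ with $g_1=1$ and $g_2=t$. Then the $t$-letters have value $1$, and $z$ and $\bar z$ have equal values. Lemma~\ref{lem:contract} gives the first system. In it, $f_1$ and $f_2$ are loops with values $t^{-1}$ and $t$, and the only left-hand sides that begin with them are $f_1f_2$ and $f_2f_1$. Its reverse is therefore relative to $\{t\}$.
\end{proof}

\section{Rewriting systems for graphs of free groups}\label{sec:free}

In this section we prove Theorems~\ref{thm:locfin} and~\ref{thm:free}, in that order.

\subsection{The locally finite case}

\begin{proof}[Proof of Theorem~\ref{thm:locfin}]
Let the stabiliser $K$ of the vertex $v$ have a one-node system with alphabet $X$. Choose an integer $\ell\geqslant1$ such that every vertex is within $\ell$ of the orbit $Gv$. Let $Y$ consist of one element from each coset $gK$ with $0<d(v,gv)\leqslant7\ell$. This is a finite set. For each vertex $q$ with $d(v,q)=6\ell$, choose $y_q\in Y$ with $d(y_qv,q)\leqslant\ell$. Define a word $\nu(g)$ over $X\cup Y$, of value $g$, by induction on $d(v,gv)$:
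\begin{itemize}
\item if $g\in K$, then $\nu(g)$ is the irreducible word for $g$ over $X$;
\item if $g\in yK$ with $y\in Y$, then $\nu(g)=y\,\nu(y^{-1}g)$;
\item if $d(v,gv)>7\ell$, then $\nu(g)=y_q\,\nu(y_q^{-1}g)$, where $q\in[v,gv]$.
\end{itemize}
To the rules for $K$ add $ay\to\nu(ay)$, for all $a\in X\cup Y$ and $y\in Y$ for which the two sides are different words. Given a word whose $Y$-letters are $y_1,\dots,y_n$, put $p_0=v$, and let $p_j$ be the image of $v$ under the prefix ending with $y_j$.

\emph{Uniqueness.} An irreducible word has the form $y_1\cdots y_nw$, with $w$ irreducible over $X$ and $\nu(y_jy_{j+1})=y_jy_{j+1}$ for all $j$. We show by induction on $n$ that it equals $\nu$ of its value. This is clear for $n\leqslant1$. If $n\geqslant2$, then $d(v,p_2)>7\ell$ and $y_1=y_q$ with $q\in[v,p_2]$. It suffices to prove the same with $p_n$ in place of $p_2$, so let $n\geqslant3$. By induction, $p_2$ is within $\ell$ of the point of $[p_1,p_n]$ at distance $6\ell$ from $p_1$. Hence $[p_1,p_2]$ and $[p_1,p_n]$ share a segment $[p_1,c]$ of length $5\ell$. As $p_1$ is within $\ell$ of $[v,p_2]$, the geodesic $[p_1,v]$ shares at most $\ell$ edges with this segment. So $c\in[v,p_2]\cap[v,p_n]$ and $d(v,c)\geqslant5\ell+5\ell-2\ell>7\ell$, as required.

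\emph{Termination.} Suppose that there is an infinite rewriting sequence. The rules for $K$ and the rules $ay\to\nu(ay)$ with $a\in X$ do not change the points $p_j$, and by themselves they terminate by the left-to-right argument. So infinitely many steps rewrite a subword $y_{j+1}y_{j+2}$. Call this a \emph{step at $j$}. It is \emph{short} if $d(p_j,p_{j+2})\leqslant7\ell$. It then deletes $p_{j+1}$ from the list of points, and also $p_{j+2}$ if $p_{j+2}=p_j$. Otherwise it is \emph{long}, and replaces $p_{j+1}$ by one or more new points.

Let $\gamma$ be the edge path that joins the successive points of the initial word by geodesics. Throughout the sequence we attach to the points integer \emph{times} $s_0<\dots<s_n$ with $d(p_j,\gamma(s_j))\leqslant\ell$. Initially these are the obvious times, and surviving points keep their times. In a long step at $j$, let $q\in[p_j,p_{j+2}]$ be at distance $6\ell$ from $p_j$. It is more than $\ell$ from both ends, so it separates $p_j$ and $\gamma(s_j)$ from $\gamma(s_{j+2})$. Hence the last time before $s_{j+2}$ at which $\gamma$ is within $6\ell$ of $p_j$ exceeds $s_j$, and $\gamma$ is then at $q$. Give this time to the first new point, which is within $\ell$ of $q$. If there are further new points, repeat with this point in place of $p_j$. In summary:
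\begin{itemize}
\item[$(*)$] the time of a new point is the last time, before that of the next surviving point, at which $\gamma$ is within $6\ell$ of the preceding point; and the distance is then exactly $6\ell$.
\end{itemize}

It follows that $n$ never exceeds the length of $\gamma$. So there is a least $j$ at which infinitely many steps occur. After discarding the start of the sequence, no step occurs at a smaller index. Then $p_j$ is constant and $p_{j+2}$ always exists.

Consider a short step at $j$, and let $m$ be the value of $s_{j+2}$ just before it. Thus $d(p_j,\gamma(m))\leqslant8\ell$. We claim that at every later stage
\begin{equation}\label{eq:inv}
s_{j+2}>m,\quad\text{and either }s_{j+1}\geqslant m\text{ or }d(p_{j+1},\gamma(m))\leqslant3\ell.
\end{equation}
This holds immediately afterwards, when $s_{j+1}\geqslant m$. It is preserved by short steps and by steps at indices greater than $j+1$. By $(*)$ it is preserved by long steps at $j+1$. Finally, suppose that a long step at $j$ produces a time $s_{j+1}<m$. Then $m$ lies between this time and the old $s_{j+2}$, so $q=\gamma(s_{j+1})$ separates $p_j$ from $\gamma(m)$. Hence $\gamma(m)$ is within $2\ell$ of $q$, and within $3\ell$ of the new $p_{j+1}$. The new $s_{j+2}$ is either the old one or is given by $(*)$, and in both cases it exceeds $m$. This proves \eqref{eq:inv}.

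By \eqref{eq:inv}, successive short steps at $j$ have strictly increasing values of $m$. So we may assume that none occur. The prefix preceding $y_{j+1}$ then changes only finitely often, by the left-to-right argument, and we may assume that it is constant, with value $g$. After a long step at $j$ we have $y_{j+1}=y_q$, where $gq=\gamma(s_{j+1})$. This remains so until the next step at $j$, which by $(*)$ cannot decrease $s_{j+1}$. If it left $s_{j+1}$ unchanged, we would have $\nu(y_{j+1}y_{j+2})=y_q\,\nu(y_{j+2})=y_{j+1}y_{j+2}$, and there would be no rule to apply. So $s_{j+1}$ increases infinitely often, which is impossible.
\end{proof}

\subsection{Subgroups of free groups}

\begin{lemma}\label{lem:hall}
A finitely generated free group has a one-node system relative to any given free subset.
\end{lemma}

\begin{proof}
By M.~Hall's theorem \cite{Hall,St}, the subset extends to a basis of a subgroup of finite index. Apply Lemma~\ref{lem:basic}(3) to free reduction in that basis.
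\end{proof}

The next fact is well known.

\begin{lemma}\label{lem:apart}
Let $C_1,\dots,C_n$ be finitely generated subgroups of infinite index in a finitely generated non-cyclic free group. Then suitable conjugates of the $C_i$ generate their free product, and this has infinite index. In particular, for every $k$, there is a subgroup $C_1*F_k$ of infinite index.
\end{lemma}

\begin{proof}
Let $a,b$ be distinct basis elements. The Stallings graph \cite{St} of $C_i$ does not cover the rose, so some vertex lacks an outgoing edge with some label $x$. Attach there an arc reading a reduced word that begins with $x$ and ends with $b$. Join the free ends of these $n$ arcs in a row by $a$-edges. The resulting finite graph is folded and is not a cover, and its fundamental group is the required free product. For the last statement take the other subgroups to be infinite cyclic.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:free}}

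We use induction on the number of edges of $\cG$, the case of no edges being clear. A non-loop edge $e$ with $C_e=G_{o(e)}$ can be collapsed. An edge with trivial group gives a free product decomposition, and the disjoint union of the alphabets and rules for two groups is a one-node system for their free product. So assume that neither occurs. If every $C_e$ has finite index in $G_{o(e)}$, apply Theorem~\ref{thm:locfin}. If $\cG$ is a single loop, apply Lemma~\ref{lem:hall} and Proposition~\ref{prop:hnn}.

In the remaining case, call an oriented edge $e$ \emph{thin} if $C_e$ has infinite index in $G_{o(e)}$. There is a thin edge, and we shall make all edges thin. If $e$ is thin, then $G_{o(e)}$ is non-cyclic, as $C_e\ne1$. By Lemma~\ref{lem:apart} we can enlarge $e$ by one element $u$ so that it stays thin. All thin edges stay thin, and every edge other than $\bar e$ with origin $o(\bar e)$ becomes thin. If there was an element $h\in G_{o(\bar e)}\smallsetminus C_{\bar e}$, then $\bar e$ becomes thin too, because $h\langle\bar u\rangle h^{-1}$ meets $C_{\bar e}*\langle\bar u\rangle$ trivially.

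Call $e$ \emph{usable} if it is thin and $C_{\bar e}\ne G_{o(\bar e)}$. Enlarging a usable edge $e$ makes all edges with origin $o(\bar e)$ thin. A thin non-loop edge is usable, and so is a loop that is thin in both directions. If the thin edge we start with is not usable, it is a loop; after enlarging it, any edge at the same vertex other than it and its reverse is usable. So we can make all edges with a certain origin thin. These edges are then all usable, and by connectedness we can continue until every edge is thin.

Conjugating an edge monomorphism within its vertex group does not change $\pi_1(\cG)$. By Lemma~\ref{lem:apart} we may therefore assume that, at each vertex $v$, the groups $C_e$ with $o(e)=v$ generate their free product. Lemma~\ref{lem:hall} gives a one-node system for $G_v$ relative to the union of their bases. Proposition~\ref{prop:onenode} completes the proof. \qed

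\section{Rewriting systems for one-relator groups}\label{sec:onerel}

The goal of this section is Theorem~\ref{thm:onerel}. We begin with a criterion for removing free factors, and then produce the admissible subgroups that it requires. We often replace $K$ by $K*F_k$ in \eqref{eq:hnn}. This replaces $G$ by $G*F_k$, and so does not affect admissibility.

\subsection{Removing the free factor}

\begin{lemma}\label{lem:freeprod}
Let $B\leqslant K$ be admissible and let $h\in K\smallsetminus B$. Then the subgroup $P=\langle B,z,hzh^{-1}\rangle$ of $K*\langle z\rangle$ equals $B*\langle z\rangle*\langle hzh^{-1}\rangle$ and is admissible.
\end{lemma}

\begin{proof}
The kernel of the retraction to $K$ is free on the $K$-conjugates of $z$. The group $B$ permutes these freely, with $z$ and $hzh^{-1}$ in different orbits. This gives the first claim.

We may assume that $K$ has a one-node system relative to a basis $S$ of $B$. Let $w\neq\epsilon$ be the transversal word for $h^{-1}B$. Adjoin $z^{\pm1}$ as in Lemma~\ref{lem:basic}(2). Add a marker $\omega$ of value $P$ and the rules
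\[
s\omega\to\omega\quad(s\in S^{\pm1}\cup\{z^{\pm1}\}),\qquad z^{\pm1}w\omega\to w\omega.
\]
The number of letters $z^{\pm1}$ never increases, and while it is constant each step makes the word before $\omega$ smaller. The only new overlaps of left-hand sides are $s^{-1}s\omega$ and $z^{\mp1}z^{\pm1}w\omega$, and they resolve. So the system is terminating and confluent. Since $P$ is generated by $S$, $z$ and $w^{-1}zw$, two words ending in $\omega$ with the same value are related by the rules and their inverses. Hence we have a coset system.
\end{proof}

\begin{proposition}\label{prop:remove}
In \eqref{eq:hnn}, suppose that $C_1$ has infinite index in a non-cyclic admissible subgroup $P_1\leqslant K$, and that $C_2$ is admissible and different from $K$. Then $G$ has a finite complete rewriting system.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:apart}, we may enlarge the edge by an element $u\in P_1$ so that $C_1*\langle u\rangle$ still has infinite index in $P_1$. By Lemma~\ref{lem:freeprod}, $C_2*\langle\bar u\rangle$ has infinite index in a non-cyclic admissible subgroup of $K*\langle\bar u\rangle$. So we may assume that each $C_i$ has infinite index in a non-cyclic admissible subgroup $P_i$.

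Take $k$ as in Corollary~\ref{cor:uniform} for both $P_1$ and $P_2$. By Lemma~\ref{lem:apart}, choose $U_i\subset P_i$ with $k$ elements such that $\langle C_i,U_i\rangle=C_i*F(U_i)$. Enlarge the edge by $U_1$ and its reverse by $U_2$. Then $G$ is an HNN-extension of
\[
L=K*F(\bar U_1)*F(\bar U_2)
\]
in which $t$ conjugates $Z_1\cup U_1\cup\bar U_2$ to $Z_2\cup\bar U_1\cup U_2$. By the choice of $k$, the group $K*F(\bar U_i)$ has a one-node system relative to $Z_i\cup U_i$. By Lemma~\ref{lem:basic}(2), $L$ has one relative to $Z_i\cup U_i\cup\bar U_{i'}$. Apply Proposition~\ref{prop:hnn}.
\end{proof}

\subsection{Admissible subgroups of HNN-extensions}

\begin{lemma}\label{lem:schottky}
In \eqref{eq:hnn}, suppose that $C_1$ and $C_2$ are admissible in $K$. Then every non-trivial finitely generated subgroup $P\leqslant G$ that acts freely on the Bass--Serre tree is admissible.
\end{lemma}

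\begin{proof}
Hyperbolic elements remain hyperbolic when $K$ is replaced by $K*F_k$. So by Corollary~\ref{cor:uniform} we may assume that the system $\cH$ of Section~\ref{sec:hnn} exists. We work with its reverse. Let $v$ be the base vertex of the tree, with stabiliser $K$. The irreducible words of $\cH$ are the usual normal forms. So if an irreducible word of the reverse ends at the node $1$ and has value $g\notin K$, then its suffix starting at the last $t$-letter determines, and is determined by, the first edge $e$ of $[v,g^{-1}v]$. Call this suffix $u_e$. If $h_e$ is its value, then $e$ joins $v$ to $h_e^{-1}v$.

The minimal subtree $T_P$ of $P$ is locally finite. Let $g_1v,\dots,g_nv$ represent the $P$-orbits of its vertices. Add markers $\omega_j$ at the node $1$, with values $g_j^{-1}P$. If $e$ is an edge at $v$ with $g_je\subset T_P$, then $g_jh_e^{-1}\in Pg_kK$ for some $k$. So we can add a value-preserving rule $u_e\omega_j\to w\omega_k$ in which $w$ has no $t$-letter. These finitely many rules decrease the number of $t$-letters, and no rule increases it. Hence the system terminates.

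Let $w\omega_j$ be irreducible, where $w$ has value $g$, and put $x=gg_j^{-1}$. The geodesic from $g_jv$ to $x^{-1}v$ does not begin with an edge of $T_P$, so $gv$ is the vertex of $xT_P$ nearest to $v$. Thus the coset $xP$ determines $gv$, and hence $j$. If $gh$ with $h\in K$ gives the same coset, then $g_jhg_j^{-1}\in P$ fixes a vertex, so $h=1$. Therefore $xP$ and the initial node determine $w\omega_j$, and we have a coset system.
\end{proof}

The next proposition is the main step in the induction. It deals with subgroups that contain the stable letter and also meet the base group.

\begin{proposition}\label{prop:sub}
In \eqref{eq:hnn}, suppose that $C_i$ is a free factor of an admissible subgroup $P_i\leqslant K$ for $i=1,2$. Let $D\leqslant P_1\cap P_2$ be finitely generated, with $t^{-1}(D\cap C_1)t=D\cap C_2$. If $M=\langle D,t\rangle$ is free, then it is admissible in $G$.
\end{proposition}

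\begin{proof}
Extend $Z_i$ to a basis $S_i$ of $P_i$. By Corollary~\ref{cor:uniform} we may assume that $K$ has one-node systems $\cS_i$ relative to $S_i$. Form $\cK$ and $\cH$ as in Section~\ref{sec:hnn}. At the node $i$, add the marker $\omega_i$ and the rules given by Lemma~\ref{lem:schreier} for $D$ and $Z_i\subseteq S_i$. We keep the name $\cH$. It still terminates, by the left-to-right argument applied to the pieces between the letters $t_i$ and $f_i$. A \emph{$Z$-letter} will mean a $Z_i$-letter at the node $i$. The rules without $t$-letters will be called \emph{local}. Apart from cancellations, no local rule has a left-hand side ending in a $Z$-letter.

A representative of a coset of $M$ can be shortened when its last syllable follows $t_{i'}$ and lies in $C_iD$. We modify $\cH$ twice, so that this is visible next to the marker.

\emph{Step 1: moving the $t$-letters to the right.} Define blocks and tidy words as in the proof of Lemma~\ref{lem:contract}. The non-local rules take each word $w$ to a unique tidy word $w^\circ$. Let $\cH'$ have the same letters as $\cH$, and the following rules:
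\begin{enumerate}
\item[(a)] $t_it_{i'}\to\epsilon$, and $t_i\bar z\to zt_i$ for $z\in Z_i^{\pm1}$;
\item[(b)] the local rules;
\item[(c)] $pt_iu\to t_iv$, whenever $p$ is a non-empty $Z_i$-word, $u$ begins with a letter that is not a $Z$-letter, and $\bar pu\to v$ is a local rule.
\end{enumerate}
The rules (a) terminate by themselves and do not change $w^\circ$. If $w\to w_1$ by (b) or (c), then $w^\circ$ contains the left-hand side of the corresponding local rule, as in the proof of Lemma~\ref{lem:contract}. Applying that rule and tidying gives $w_1^\circ$. So $\cH'$ terminates.

If no rule (a) applies to $w$, then each block of $w$ is a $Z$-word followed by at most one $t$-letter. The map $w\mapsto w^\circ$ is a bijection from these words to the tidy words. A left-hand side occurring in $w^\circ$ either occurs in $w$, up to changing the node of a cancellation, or is interrupted in $w$ by a $t$-letter just after its initial $Z$-letters, and then (c) applies. Hence $w\mapsto w^\circ$ is a bijection between the irreducible words of $\cH'$ and those of $\cH$.

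\emph{Step 2: recording the last $t$-letter.} Define $\cH''$ with nodes $(i,c)$, where $i,c\in\{1,2\}$, and $\infty$. We call $c$ the colour. The letters are as follows.
\begin{itemize}
\item Each letter of $\cK$ from $i$ to $j$ has a copy from $(i,c)$ to $(j,c)$ for each $c$.
\item The letter $t_i$ has a copy from $(i,c)$ to $(i',i')$ for each $c$.
\item The marker $\omega_i$ has a single copy, from $(i,i)$, whose value is now $M$.
\item There are letters $\rho$ from $(i,c)$ to $(i,c')$, of value $1$.
\end{itemize}
In every rule of $\cH'$ other than $t_it_{i'}\to\epsilon$, the two sides have the same $t$-letters and the same marker, if any. So each lift of the left-hand side to $\cH''$ determines a lift of the right-hand side with the same end nodes. Take all these lifted rules, together with
\begin{gather*}
t_it_{i'}\to\epsilon\text{ or }\rho,\qquad t_i\omega_{i'}\to\omega_i\text{ or }\rho\omega_i,\\
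\rho\rho\to\epsilon,\qquad\rho t_i\to t_i,\qquad\rho\omega_i\to f_i\omega_{i'},\qquad\rho x\to x\rho,
\end{gather*}
where $x$ runs over the letters of $\cK$, and the alternatives in the first line are decided by the initial colour. All rules preserve values, because $M$ contains $D$ and $t$.

The rules in the first line decrease the number of $t$-letters, and the others preserve it. While it is constant, the number of letters $\rho$ does not increase. While both numbers are constant, each step is either $\rho x\to x\rho$, or becomes a step of $\cH'$ when colours and letters $\rho$ are forgotten. So $\cH''$ terminates. In an irreducible word, $\rho$ can only come last. So the irreducible words between nodes other than $\infty$ are the lifts of irreducible words of $\cH'$, followed by $\rho$ if the terminal colour requires it. Without its markers, $\cH''$ is therefore a system for $G$.

\emph{Step 3: cosets.} By forgetting colours and tidying, the irreducible words from $(i,c)$ to $\infty$ correspond bijectively to those irreducible words
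\[
w_0t_{i_1}w_1\cdots t_{i_n}w_n\omega_j
\]
of $\cH$ that start at $i$ and satisfy one of the following: either $n=0$ and $j=c$; or $n\geqslant1$, $j=i_n'$ and $w_n$ is not a $Z$-word. The last condition expresses the absence of the subword $t_{i_n}\omega_j$ before tidying. In both cases $w_n$ is determined by its initial node and by the coset $w_nD$. In the second case $w_n$ is a word of $\cS_j$, and $w_n\notin C_jD$ by Lemma~\ref{lem:schreier}.

Suppose that two such words represent the same coset of $M$. Let their values without the markers be $g$ and $gm$, where the second word has no more $t$-letters than the first. Write $m=d_0t^{\pm1}d_1\cdots t^{\pm1}d_k$, with $d_0,\dots,d_k\in D$ and $k$ minimal. This expression is reduced in the sense of Britton's lemma, by the hypothesis on the $D\cap C_i$. Its product with the expression for $g$ is reduced too, since a pinch at the junction would require $w_nd_0\in C_j$. So the second word has $n+k$ of the $t$-letters, and $k=0$. By the normal form theorem the two words agree up to the last $t$-letter, and their last syllables lie in the same coset of $D$. Hence they are equal, and $\cH''$ is a coset system for $M$.
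\end{proof}

\subsection{Magnus subgroups}

We recall the Magnus--Moldavanskii splitting; see \cite[Section IV.5]{LS}. Let $G=\langle X\mid r\rangle$, with $X$ finite and $r$ non-empty and cyclically reduced. By the Freiheitssatz, a subset of $X$ that omits a letter occurring in $r$ is free in $G$. The subgroup it generates is a \emph{Magnus subgroup}.

Suppose that $t\in X$ has exponent sum zero in $r$. Put $x_j=t^{-j}xt^j$ for $x\in X\smallsetminus\{t\}$. Deleting the letters $t^{\pm1}$ from $r$ and attaching subscripts to the others rewrites $r$ as a cyclically reduced word $r^*$ in the $x_j$. Conjugating $r$ by a power of $t$ shifts all subscripts. If $t$ occurs in $r$, then at least two subscripts occur. For each $x$ choose a non-empty finite interval $I_x\subset\Z$ containing the subscripts with which $x$ occurs, and put
\[
K=\langle x_j\ (j\in I_x)\mid r^*\rangle.
\]
Let $Z_1$ consist of the generators with $j<\max I_x$, and $Z_2$ of those with $j>\min I_x$. If each $Z_i$ omits a letter of $r^*$, then $G$ is the HNN-extension \eqref{eq:hnn}, with $t^{-1}x_jt=x_{j+1}$.

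We mostly use the following choice. Let $a\neq t$ occur in $r$. Shift so that its least subscript is $0$, let $m$ be its greatest, and put $I_a=[0,m]$. For all other $x$ put $I_x=[-N,N]$, where $N$ exceeds the absolute value of every subscript in $r^*$. We call this the \emph{splitting along $(t,a)$}. Let $P_1$ and $P_2$ be the Magnus subgroups of $K$ that omit only $a_m$ and only $a_0$, respectively. Let $D$ be generated by the $x_j$ with $x\ne a$. Then $C_i$ and $D$ are generated by subsets of the basis of $P_i$. It follows that
\begin{equation}\label{eq:D}
t^{-1}(D\cap C_1)t=D\cap C_2,\qquad\langle D,t\rangle=\langle X\smallsetminus\{a\}\rangle.
\end{equation}

The next proof splits $G*\Z$ in place of $G$, as in Wise's version of the hierarchy \cite{Wise}, and shortens the relator by viewing it in an infinite cyclic cover, as in \cite{Lin}.

\begin{theorem}\label{thm:magnus}
Magnus subgroups of finitely generated one-relator groups are admissible.
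\end{theorem}

\begin{proof}
It suffices to treat $M=\langle X\smallsetminus\{a\}\rangle$, where $a$ occurs in $r$. We use induction on the length of $r$. If $r$ is a power of $a$, then $G$ is the free product of a finite group with $M$, and Lemma~\ref{lem:basic} applies. So let $b\neq a$ also occur in $r$. Write $\sigma_x$ for the exponent sum of $x$ in $r$.

Suppose that $\sigma_a=0$. Split $G$ with stable letter $a$, taking every $I_x$ to be $[0,m]$, where $0$ and $m\geqslant1$ are the least and greatest subscripts in $r^*$. As $r^*$ is shorter than $r$, both $C_i$ are admissible in $K$. By Corollary~\ref{cor:uniform} and Proposition~\ref{prop:hnn}, $C_1$ is admissible in $G$. Hence so is $M\leqslant C_1$.

Suppose that $\sigma_a\neq0$. Define $\phi\colon G\to\Z$ by $\phi(b)=\sigma_a$, $\phi(a)=-\sigma_b$, and $\phi(x)=0$ for the other generators. For a new letter $t$, the group $G*\langle t\rangle$ is a one-relator group on $t$ and the elements $\tilde x=xt^{-\phi(x)}$, and $t$ has exponent sum zero in its relator. Split it along $(t,\tilde a)$. Then $\langle D,t\rangle=M*\langle t\rangle$. By \eqref{eq:D}, Proposition~\ref{prop:sub} and Corollary~\ref{cor:uniform}, it is enough to show that $P_1$ and $P_2$ are admissible in $K$.

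The word $r^*$ is obtained from $r$ by replacing each occurrence of a letter $x$ by some $\tilde x_j$, so it has the same length as $r$. Regard $\tilde x_j$ as an edge from $j$ to $j-\phi(x)$ in a graph with vertex set $\Z$. Since $t^{-j}x=\tilde x_jt^{-(j-\phi(x))}$, the word $r^*$ is a closed path. It crosses some edge $e=\tilde b_j$, and this is not a loop. Put $c_q=e$ if $q$ is the terminal vertex of $e$, and $c_q=1$ otherwise. Replace each generator $y\ne e$ of $K$, running from $p$ to $q$, by $c_pyc_q^{-1}$. This is a change of free basis, after which the relator is $r^*$ with the letters $e^{\pm1}$ deleted. The new relator is shorter than $r$. It is cyclically reduced because $e$ is not a loop, so it involves the replacements of $\tilde a_0$ and $\tilde a_m$. Since $e\in P_1\cap P_2$, both $P_i$ are Magnus subgroups for the new presentation. They are admissible by induction.
\end{proof}

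To use Proposition~\ref{prop:remove} for two-generator groups, we need admissible subgroups larger than Magnus subgroups.

\begin{proposition}\label{prop:room}
Let $G=\langle X\mid r\rangle$ with $|X|\geqslant3$, let $a$ occur in $r$, and suppose that $M=\langle X\smallsetminus\{a\}\rangle$ is not all of $G$. Then $G$ has an admissible subgroup $M*\langle z\rangle$ with $z\neq1$.
\end{proposition}

\begin{proof}
After a change of basis in the free group on $X\smallsetminus\{a\}$, some $t\ne a$ has exponent sum zero in $r$. Split along $(t,a)$, and choose $b\in X\smallsetminus\{a,t\}$. The letters $b_{-N}$ and $b_N$ do not occur in $r^*$. So, with $W=\langle b_{-N},b_N\rangle$, we have $K=K_0*W$ and $D=D_0*W$, where $K_0$ and $D_0$ are generated by the remaining letters. Note that $a_0\notin D$, since $M\neq G$. Put
\[
\beta=b_{-N}b_N,\qquad z=a_0\beta a_0^{-1}.
\]

Now $K=K_1*\langle\beta\rangle$ for the one-relator group $K_1=K_0*\langle b_N\rangle$. Each of $P_1$, $P_2$ and $D$ is the free product of $\langle\beta\rangle$ with a Magnus subgroup of $K_1$. By Theorem~\ref{thm:magnus} and Lemma~\ref{lem:freeprod}, the group $P_i^+=\langle P_i,z\rangle$ is admissible and equals either $P_i$ or $P_i*\langle z\rangle$. So it has $C_i$ as a free factor. Similarly $D^+=\langle D,z\rangle$ equals $D*\langle z\rangle$.

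We claim that $D^+\cap C_i=D\cap C_i$. The kernel of the retraction $K\to K_0$ is the free product of the groups $gWg^{-1}$, for $g\in K_0$. The group $D^+$ is the semidirect product of $D_0$ with the subgroup generated by the $dWd^{-1}$ and the $da_0\langle\beta\rangle a_0^{-1}d^{-1}$, for $d\in D_0$. These lie in distinct factors. For either sign, $K_0*\langle b_{\pm N}\rangle$ meets the kernel in the free product of the $g\langle b_{\pm N}\rangle g^{-1}$. Since $\langle\beta\rangle\cap\langle b_{\pm N}\rangle=1$, comparing normal forms gives $D^+\cap(K_0*\langle b_{\pm N}\rangle)\leqslant D$. The claim follows, as $C_1\leqslant K_0*\langle b_{-N}\rangle$ and $C_2\leqslant K_0*\langle b_N\rangle$.

By \eqref{eq:D} and Britton's lemma, $\langle D^+,t\rangle$ is the HNN-extension of $D*\langle z\rangle$ over the groups $D\cap C_i$. This is $M*\langle z\rangle$, and it is admissible by Proposition~\ref{prop:sub}.
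\end{proof}

\subsection{Proof of Theorem~\ref{thm:onerel}}

One case is not covered by Proposition~\ref{prop:remove}, and for it we use the following lemma.

\begin{lemma}\label{lem:ascending}
Let $K$ be an ascending HNN-extension of a finitely generated free group $L$, and let $\phi\colon K\to\Z$ be the exponent sum of the stable letter. If $\phi(x)\ne0$, then $K$ has a one-node system relative to $\{x\}$.
\end{lemma}

\begin{proof}
Choose the stable letter $s$ so that $s^{-1}Ls\leqslant L$. Every element of $K$ has the form $s^ius^{-j}$ with $u\in L$. So after inverting and conjugating $x$, we may assume that $x=s^pu$ with $p>0$ and $u\in L$. Then $x^{-1}Lx\leqslant L$, and the finite index subgroup $\phi^{-1}(p\Z)=\langle L,x\rangle$ is an ascending HNN-extension of $L$ with stable letter $x$. Apply Lemma~\ref{lem:hall}, the second conclusion of Proposition~\ref{prop:hnn}, and Lemma~\ref{lem:basic}(3).
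\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onerel}]
Let $G=\langle X\mid r\rangle$. Free and cyclic groups have one-node systems, so assume that $r\neq1$ and $|X|\geqslant2$. After a change of basis, some $t\in X$ has exponent sum zero in the cyclically reduced word $r$. Choose $a\ne t$ occurring in $r$, and split along $(t,a)$. By Theorem~\ref{thm:magnus}, the $C_i$ and $P_i$ are admissible in $K$. If some $C_i$ equals $K$, then $K$ is free and Theorem~\ref{thm:free} applies. So assume that both are proper.

If $|X|\geqslant3$, then $C_1$ is a proper free factor of the non-cyclic group $P_1$, and Proposition~\ref{prop:remove} applies.

Now let $X=\{t,a\}$, so that $K=\langle a_0,\dots,a_m\mid r^*\rangle$ and $C_i=P_i$. If $m=0$, then $G$ is the free product of a finite cyclic group with $\Z$, and Lemma~\ref{lem:basic} applies. If $m\geqslant2$, apply Proposition~\ref{prop:room} to $C_1\leqslant K$, and then Proposition~\ref{prop:remove}.

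There remains the case $m=1$. Here $C_1=\langle a_0\rangle$, $C_2=\langle a_1\rangle$, and $r^*$ involves both letters. Choose an epimorphism $\phi\colon K\to\Z$ and a basis $\{s,c\}$ of $F(a_0,a_1)$ with $\phi(s)=\pm1$ and $\phi(c)=0$. If $\phi$ kills $a_0$ or $a_1$, take $c$ to be that letter and $s$ to be the other. Split $K$ along $(s,c)$, with base group $L$ and associated subgroups $E_1,E_2$. These are admissible in $L$ by Theorem~\ref{thm:magnus}.

Suppose first that some $E_i$ equals $L$, so that $K$ is an ascending HNN-extension of the free group $L$. We claim that $K$ has a one-node system relative to $\{a_j\}$, for each $j\in\{0,1\}$. If $\phi(a_j)\neq0$, this is Lemma~\ref{lem:ascending}. Otherwise $a_j=c_0$. Since $s$ then occurs in $r^*$, this element belongs to the basis of $E_1$, and the claim follows from Lemma~\ref{lem:hall} and Proposition~\ref{prop:hnn}. A further application of Proposition~\ref{prop:hnn} gives a one-node system for $G$.

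Suppose finally that both $E_i$ are proper. The roles of $C_1$ and $C_2$ are exchanged by inverting $t$, so we may assume that $\phi(a_0)\ne0$. Then $a_0$ is hyperbolic on the Bass--Serre tree of $K$. Choose $l\in L\smallsetminus(E_1\cup E_2)$. The axes of $s$ and $lsl^{-1}$ meet in a single vertex, so the elements $s^nlsl^{-1}s^{-n}$ have pairwise disjoint axes. One of these elements, say $g$, has an axis sharing no end with that of $a_0$. For large $n$, the axis of $z=g^na_0g^{-n}$ is then disjoint from that of $a_0$. Two hyperbolic elements with disjoint axes generate a free group of rank two that acts freely \cite[Section 2]{CM}. So $\langle a_0,z\rangle$ is admissible in $K$ by Lemma~\ref{lem:schottky}, and it contains $C_1$ with infinite index. Proposition~\ref{prop:remove} completes the proof.
\end{proof}

The Baumslag--Gersten group falls under the ascending case with $m=1$, where $K=\langle a_0,a_1\mid a_1^{-1}a_0a_1=a_0^2\rangle$.

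\section{Final remarks and questions}

We have removed free factors by exploiting a splitting of the group. This does not decide whether a finite complete rewriting system for $G*\Z$ always yields one for $G$ \cite[Question 5.3]{GL}. By Lemma~\ref{lem:basic}(1), a positive answer would also settle the following.

\begin{question}
If a group has a system with finitely many nodes, must it have one with a single node?
\end{question}

Theorem~\ref{thm:locfin} and Proposition~\ref{prop:onenode} are special cases of the combination theorem for $\pi_1(\cG)$ asked for in \cite[Question 5.1]{GL}. We have not proved that theorem in general.

Lastly, Theorem~\ref{thm:onerel} concerns one-relator groups themselves. Our induction controls only Magnus subgroups and some subgroups close to them, so it leaves open a possibility raised in \cite{GL}.

\begin{question}
Does every finitely generated subgroup of a one-relator group have a finite complete rewriting system?
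\end{question}

\end{document}
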